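\documentclass{amsart}
\usepackage{amssymb, amsmath, url}
\usepackage{mathabx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\bGc}{\widecheck{\mathbf{\Gamma}}}
\newcommand{\bL}{\mathbf{\Lambda}}
\newcommand{\bLc}{\widecheck{\mathbf{\Lambda}}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bdelta}{\boldsymbol{\delta}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\KP}{\mathsf{KP}}
\newcommand{\cof}{\mathsf{cof}}
\newcommand{\wad}{\mathsf{w}}
\newcommand{\oo}{\mathsf{o}}
\newcommand{\PP}{\mathcal{P}}
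\newcommand{\cat}{{}^{\frown}}

\begin{document}

\title{Refuting Steel's conjecture on Wadge classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Steel conjectured in 1981 that, under the Axiom of Determinacy, the first non-selfdual Wadge classes above a projective algebra of regular Wadge rank are closed under finite unions and intersections. We prove that this conjecture is false, and that counterexamples occur cofinally in the Wadge hierarchy. The ranks of our counterexamples even have the strong partition property. In particular, there are strong partition cardinals below $\Theta$ that are not the prewellordering ordinal of any non-selfdual Wadge class closed under finite unions and intersections.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sectionintroduction}

Our base theory is $\ZF+\DC$, and the Axiom of Determinacy ($\AD$) is assumed in all that follows. A \emph{real} is an element of $\omega^\omega$. A \emph{Wadge class} is the collection of all continuous preimages of a single set of reals. The complements of the members of a class $\bG$ form the \emph{dual} class $\bGc$, and $\bG$ is \emph{selfdual} when the two coincide.

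Building on work of Louveau, Carroy, Medini and M\"{u}ller \cite[Theorem 22.2]{cmm} showed that two explicit operations generate all non-selfdual Wadge classes from those of level $\omega_1$, which are the ones closed under Borel preimages. The classes of level $\omega_1$ themselves are taken as given in that construction. Much of what is known about them goes back to Kechris, Solovay and Steel (see \cite{kechris}, \cite{kss} and \cite{steel}), whose aim was to read off the properties of such a class from its position in the Wadge hierarchy.

The central case is the following. A \emph{projective algebra} is a collection $\bD\subsetneq\PP(\omega^\omega)$ that contains the open sets and is closed under continuous preimages, complements, finite unions and projections. It is an initial segment of the Wadge hierarchy, whose length is denoted by $\oo(\bD)$. The next theorem, from \cite{steel}, describes what comes immediately after it (see \cite{andrettalouveau} and \cite[Section 2]{jackson} for surveys).

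\begin{theorem}[Steel]\label{steeltheorem}
Let $\bD$ be a projective algebra such that $\oo(\bD)$ has uncountable cofinality. Then there exists a unique non-selfdual Wadge class $\bG$ with the prewellordering property such that $\bG\cap\bGc=\bD$. The class $\bG$ is closed under finite intersections and universal quantification over the reals. Furthermore, $B\cup C\in\bG$ whenever $B\in\bG$ and the complement of $C$ is $\lambda$-Suslin for some $\lambda<\cof(\oo(\bD))$.
\end{theorem}

This $\bG$ is known as the \emph{Steel class} of $\bD$, and the closure properties just listed imply that it has level $\omega_1$. The theorem leaves open whether $\bG$ is closed under finite unions. That property is what makes the usual boundedness arguments available, and it separates the projective-like hierarchies of type II from those of types III and IV in the classification of \cite{kss}. The following necessary condition is essentially contained in \cite{kkmw} (see also \cite[Section 2]{jackson}).

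\begin{theorem}[Kechris, Kleinberg, Moschovakis, Woodin]\label{kkmwtheorem}
If the Steel class of $\bD$ is closed under finite unions, then $\oo(\bD)$ has the strong partition property. In particular, $\oo(\bD)$ is regular.
\end{theorem}

Steel conjectured in \cite{steel} that regularity is also sufficient.

\begin{conjecture}[Steel]\label{steelconjecture}
Let $\bD$ be a projective algebra such that $\oo(\bD)$ is a regular uncountable cardinal. Then the Steel class of $\bD$ is closed under finite unions.
\end{conjecture}

The last part of Theorem \ref{steeltheorem} is the main evidence for this. If $\oo(\bD)$ is regular and every member of $\bD$ is $\lambda$-Suslin for some $\lambda<\oo(\bD)$, it gives closure under unions with members of $\bD$. The difficulty lies in the regions of the Wadge hierarchy where no such Suslin representations exist.

Our main result, Theorem \ref{main}, shows that Conjecture \ref{steelconjecture} is false. It says more than this in three respects. First, the algebra $\bD$ can be chosen to contain any given set of reals, so the conjecture fails cofinally often in every model of $\AD+\DC$. Second, the cardinal $\oo(\bD)$ has the strong partition property. Hence the converse of Theorem \ref{kkmwtheorem} fails as well, and the conjecture cannot be repaired by replacing regularity with a partition property. Third, $\oo(\bD)$ is not the prewellordering ordinal of any non-selfdual Wadge class closed under finite unions and intersections. So it is a strong partition cardinal of a different kind from $\omega_1$, $\bdelta^1_3$, $\bdelta^2_1$ and those given by Theorem \ref{kkmwtheorem}.

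We are not aware of an earlier counterexample. A positive solution of the conjecture was claimed in the dissertation \cite{atmai}. Theorem \ref{main} is incompatible with that claim, which is one reason for giving all details.

The idea is to run the same definitions in many admissible levels of $L(A,\omega^\omega)$ at once. We view reals as programs, and let $D$ be the set of programs that halt in each level up to a certain last one. The last level is chosen so that halting in all earlier levels implies halting there. As a consequence, the set $D$ itself belongs to the algebra $\bD$ that its members describe. Its halting times form a norm of length $\oo(\bD)$ that is bounded on analytic sets, and this destroys closure under unions. It also blocks the usual proof of regularity, which needs every set of codes in $\bD$ to be bounded. The new ingredient is that determinacy provides strategies that respect all levels simultaneously (Lemma \ref{domination}), and that these can be iterated transfinitely.

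Several of our tools are classical. Games in which the first player to produce a bad code loses are due to Solovay and Martin. The self-referential iteration in Section \ref{sectionregularity} is modeled on the proof of Moschovakis's Coding Lemma (see \cite[Section 7D]{moschovakis}). Section \ref{sectionpartition} adapts Martin's partition game, in the form used in \cite{kkmw}. Reflection to lower levels of $L(\omega^\omega)$ is combined with games in Woodin's construction of measures on $\bdelta^2_1$ (see \cite[Section 4]{koellnerwoodin}). Functions defined uniformly over all admissible sets are familiar from generalized recursion theory (see \cite{vandewiele}).

\section{Preliminaries and notation}\label{sectionpreliminaries}

Tuples and countable sequences of integers and reals are coded by reals in a fixed recursive way, so relations on $\omega^\omega$ count as sets of reals. We fix a map $t\mapsto f_t$ from the reals onto the continuous functions $\omega^\omega\longrightarrow\omega^\omega$ such that the relation $f_t(x)=y$ is definable in second-order arithmetic. A projective algebra contains every set that is definable in second-order arithmetic from finitely many of its members and real parameters.

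When we say that Player I plays $x$ and Player II plays $y$, we mean that they take turns in playing the digits of these reals. A strategy will be identified with the continuous function that sends the real played by the opponent to the response.

If $R$ is a well-founded relation on $\omega^\omega$, the rank of a point is given by $\rho(x)=\sup\{\rho(y)+1:y\mathrel{R}x\}$, and the \emph{rank} of $R$ is $\sup\{\rho(x)+1:x\in\omega^\omega\}$. By $\DC$, a relation is ill-founded iff some real codes an infinite descending sequence for it.

We write $B\leq C$ if $B$ is a continuous preimage of $C$, and $B<C$ if in addition $C\nleq B$. Wadge's Lemma states that $B\leq C$ or $\omega^\omega\setminus C\leq B$ for all $B$ and $C$, and the Martin--Monk theorem states that $<$ is well-founded (see \cite[Section 4]{cmm}). We denote by $\wad(B)$ the rank of $B$ with respect to $<$, so that $\oo(\bD)=\{\wad(B):B\in\bD\}$. By Wadge's Lemma, if $\bD$ is a projective algebra and $\bL$ is a Wadge class, then $\bL\subseteq\bD$ or $\bD\subseteq\bL$. Every non-selfdual Wadge class $\bL$ has a \emph{universal set}, that is, a set $U\in\bL$ whose sections $U_c$ for $c\in\omega^\omega$ are exactly the members of $\bL$ (see \cite[Corollary 10.3 and Theorem 22.2]{cmm}). The \emph{prewellordering ordinal} of $\bL$ is the supremum of the lengths of the prewellorderings in $\bL\cap\bLc$. The supremum of the lengths of all prewellorderings of the reals is denoted by $\Theta$.

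The following lemma is well-known.

\begin{lemma}\label{wadgerank}
Let $\bD$ be a projective algebra, and let $B\in\bD$.
\begin{enumerate}
\item\label{wadgerankone} Some well-founded relation in $\bD$ has rank greater than $\wad(B)$.
\item\label{wadgeranktwo} Some well-founded relation in $\bD$ has rank at least as large as that of every well-founded relation $R$ such that $\wad(R)\leq\wad(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (\ref{wadgerankone}), use the relation $\{(s,t):f_s^{-1}[B]<f_t^{-1}[B]\}$. For (\ref{wadgeranktwo}), pick $B'\in\bD$ such that $B\leq B'$ and $\omega^\omega\setminus B\leq B'$. By Wadge's Lemma, $R\leq B'$ whenever $\wad(R)\leq\wad(B)$. Now relate $(s,x)$ to $(t,y)$ iff $s=t$, the relation $f_t^{-1}[B']$ is well-founded, and $(x,y)\in f_t^{-1}[B']$.
\end{proof}

Given an infinite cardinal $\delta$ and $H\subseteq\delta$, we denote by $[H]^\delta$ the set of strictly increasing functions $\delta\longrightarrow H$. We say that $\delta$ has the \emph{strong partition property} if for every $X\subseteq[\delta]^\delta$ there exists $H\subseteq\delta$ of order type $\delta$ such that $[H]^\delta\subseteq X$ or $[H]^\delta\cap X=\varnothing$.

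Finally, we state the Uniform Coding Lemma, which is needed only in Section \ref{sectionpartition}. For a proof, see \cite{kkmw} or \cite[Section 3.2]{koellnerwoodin}. The version below is obtained from the one in \cite{koellnerwoodin} by projecting onto the second coordinate.

\begin{theorem}[Uniform Coding Lemma]\label{uniformcoding}
There is a formula of second-order arithmetic with two additional predicates, defining a set $\mathsf{U}(e,P,Q)\subseteq\omega^\omega$ from a real $e$ and sets $P,Q\subseteq\omega^\omega$, that has the following property. Let $\pi$ be a map from a set of reals onto an ordinal $\delta$, and let $(Z_\xi:\xi<\delta)$ be a sequence of non-empty sets of reals. Then there exists $e\in\omega^\omega$ such that
$$
\varnothing\neq\mathsf{U}\big(e,\{x:\pi(x)<\xi\},\{x:\pi(x)=\xi\}\big)\subseteq Z_\xi
$$
for every $\xi<\delta$.
\end{theorem}

\section{Admissible levels: basic facts}\label{sectionadmissible}

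From here to the end of Section \ref{sectionclosure}, we fix a set $A\subseteq\omega^\omega$. We denote by $L_\alpha$ the $\alpha$-th level of $L(A,\omega^\omega)$, where $L_0$ is the transitive closure of $\{A,\omega^\omega\}$. Formulas are in the language of set theory with constants for $A$ and $\omega^\omega$. In particular, quantifiers over the reals are bounded. The ordinals in $L_\alpha$ are exactly those below $\alpha$, provided that $\alpha\geq\omega^2$.

We call $\alpha$ \emph{admissible} if $L_\alpha$ is a model of Kripke--Platek set theory $\KP$. There is a proper class of such ordinals, and they are limit ordinals greater than $\omega^2$. We will use the following standard facts (see \cite[Chapters I--III]{barwise}). An admissible level satisfies $\Delta_1$-separation, $\Sigma_1$-collection and $\Sigma_1$-replacement. Over such a level, the function $\beta\mapsto(L_\alpha:\alpha\leq\beta)$ is $\Sigma_1$, satisfaction in set-sized structures is $\Delta_1$, and the $\Sigma_1$ relations are closed under bounded quantification. The formulas involved do not depend on the level.

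\begin{definition}
An ordinal $\gamma$ is a \emph{mark} if it is admissible or a limit of admissible ordinals. Given a mark $\gamma$, let $\gamma^\ast$ be the least admissible ordinal above $\gamma$, and set $W_\gamma=L_{\gamma^\ast}$.
\end{definition}

Notice that $\gamma^\ast$ is also the least mark above $\gamma$. Therefore $W_{\gamma'}\subseteq L_\gamma\in W_\gamma$ whenever $\gamma'<\gamma$ are marks. The letters $\gamma$ and $\gamma'$ will always denote marks. We say that something is \emph{uniformly} $\Sigma_1$ (or $\Delta_1$) if it has such a definition over $W_\gamma$, with $\gamma$ as a parameter, by formulas that do not depend on $\gamma$.

Fix a recursive enumeration $(\theta_n:n\in\omega)$ of the $\Sigma_1$ formulas in three free variables.

\begin{definition}
Let $\gamma$ be a mark, and let $x=(n)\cat p\in\omega^\omega$. We say that $x$ \emph{halts at $\gamma$} if there exists $\beta$ such that $\gamma<\beta<\gamma^\ast$ and $L_\beta\vDash\exists w\,\theta_n(\gamma,p,w)$. In this case, $|x|_\gamma$ is the least such $\beta$. Otherwise we set $|x|_\gamma=\infty$, which is regarded as greater than every ordinal. Define
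\begin{align*}
D_\gamma&=\{x\in\omega^\omega:x\text{ halts at every mark }\gamma'<\gamma\},\\
E_\gamma&=\{x\in\omega^\omega:x\text{ halts at every mark }\gamma'\leq\gamma\}.
\end{align*}
\end{definition}

Thus $E_\gamma\subseteq D_\gamma$, and $D_\gamma=\bigcap_{\gamma'<\gamma}E_{\gamma'}$. The next lemma says that $W_\gamma$ has complete knowledge of the earlier marks, and partial knowledge of $\gamma$.

\begin{lemma}\label{definability}
Let $\gamma$ be a mark.
\begin{enumerate}
\item\label{definabilitypast} The function $(\gamma',x)\mapsto|x|_{\gamma'}$, defined for marks $\gamma'<\gamma$ and $x\in\omega^\omega$, is an element of $W_\gamma$ with a uniformly $\Sigma_1$ definition. The same holds for $D_\gamma$.
\item\label{definabilitypresent} The relations $|x|_\gamma=\beta$ and $|x|_\gamma\leq\beta$, for $x\in\omega^\omega$ and $\beta<\gamma^\ast$, are uniformly $\Delta_1$.
\item\label{definabilitycollection} If $S\in W_\gamma$ is a set of reals that halt at $\gamma$, then there exists $\beta<\gamma^\ast$ such that $|y|_\gamma\leq\beta$ for every $y\in S$.
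\item\label{definabilitywitness} If $W_\gamma\vDash\exists w\,\theta_n(\gamma,p,w)$, then $x=(n)\cat p$ halts at $\gamma$, and there exists $w\in L_{|x|_\gamma}$ such that $W_\gamma\vDash\theta_n(\gamma,p,w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\gamma'<\gamma$ then $(\gamma')^\ast\leq\gamma$. So the marks below $\gamma$ and the values $|x|_{\gamma'}$ can be read off from the satisfaction relations of the structures $L_\alpha$ for $\alpha\leq\gamma$. This gives (\ref{definabilitypast}). In the same way, the relations in (\ref{definabilitypresent}) can be read off from the structures $L_\alpha$ for $\alpha\leq\beta$. Item (\ref{definabilitycollection}) follows from (\ref{definabilitypresent}) by $\Sigma_1$-collection. Item (\ref{definabilitywitness}) holds because $\gamma^\ast$ is a limit ordinal and $\Sigma_1$ formulas persist upwards.
\end{proof}

\begin{definition}
A mark $\kappa$ is \emph{reflecting} if $D_\kappa=E_\kappa$.
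\end{definition}

In other words, a real that fails to halt at $\kappa$ already fails to halt at an earlier mark.

\begin{proposition}\label{reflectingexists}
There exists a reflecting mark.
\end{proposition}
\begin{proof}
Otherwise $D_\gamma\subseteq E_{\gamma'}\subsetneq D_{\gamma'}$ whenever $\gamma'<\gamma$. Then $\gamma\mapsto D_\gamma$ would inject a proper class into $\PP(\omega^\omega)$.
\end{proof}

\section{Uniform families: basic facts}\label{sectionuniformbasic}

In this section we define the algebra that will refute Conjecture \ref{steelconjecture}. Fix a reflecting mark $\kappa$. Until the end of Section \ref{sectionclosure}, we only consider marks $\gamma\leq\kappa$. Set
$$
D=D_\kappa=E_\kappa,
$$
and observe that $D\subseteq E_\gamma$ for every $\gamma$. Let $\delta$ be the order type of $\{|x|_\kappa:x\in D\}$. Given $x\in D$, let $\|x\|$ be the position of $|x|_\kappa$ in this set. Thus $x\mapsto\|x\|$ maps $D$ onto $\delta$, and $\|x\|\leq\|y\|$ iff $|x|_\kappa\leq|y|_\kappa$.

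\begin{definition}
A family $(Y_\gamma)$, indexed by the marks $\gamma\leq\kappa$, is \emph{uniform} if there exist a $\Sigma_1$ formula $\theta$ and a real $p$ such that, for every $\gamma$, the set $Y_\gamma$ is the unique $w\in W_\gamma$ for which $W_\gamma\vDash\theta(\gamma,p,w)$. Define
$$
\bD=\{Y_\kappa:(Y_\gamma)\text{ is a uniform family of sets of reals}\}.
$$
\end{definition}

Uniform families are preserved by applications of $\Delta_1$-separation and $\Sigma_1$-replacement, as long as the same formulas and real parameters are used at every mark. In particular, they are preserved by definitions in second-order arithmetic. The constant families with values $A$ and $\omega^\omega$ are uniform, and so is $(D_\gamma)$ by Lemma \ref{definability}.\ref{definabilitypast}. If $a\in D$ then the family of ordinals $(|a|_\gamma)$ is uniform by Lemma \ref{definability}.\ref{definabilitypresent}.

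Given $a\in D$, define
$$
{\preceq_a}=\{(x,y)\in D\times D:\|x\|\leq\|y\|\leq\|a\|\}.
$$
This is a prewellordering of length $\|a\|+1$.

\begin{proposition}\label{algebra}
The collection $\bD$ is a projective algebra. It contains $A$, $D$, and $\preceq_a$ for every $a\in D$.
\end{proposition}
\begin{proof}
The remarks above give the closure properties, and show that $\bD$ contains $A$, $D=D_\kappa$ and the open sets. Each member of $\bD$ is determined by a formula and a real, so $\bD\neq\PP(\omega^\omega)$ by Cantor's theorem. Finally, $\preceq_a$ is the last term of the family
$$
Y_\gamma=\{(x,y)\in D_\gamma\times D_\gamma:|x|_\gamma\leq|y|_\gamma\leq|a|_\gamma\},
$$
which is uniform by Lemma \ref{definability}.\ref{definabilitypresent}.
\end{proof}

Since $D\in\bD$, it is not true that every subset of $D$ that belongs to $\bD$ is bounded. The next lemma is our substitute for this: boundedness does hold for sets that consist of halting reals at \emph{every} mark.

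\begin{lemma}\label{boundedness}
Let $(S_\gamma)$ be a uniform family such that $S_\gamma\subseteq E_\gamma$ for every $\gamma\leq\kappa$. Then there exists $b\in D$ such that $\|y\|<\|b\|$ for every $y\in S_\kappa$.
\end{lemma}
\begin{proof}
Let $p$ be the real parameter in the definition of $(S_\gamma)$. Pick $n$ such that $\theta_n(\gamma,p,\beta)$ expresses over each $W_\gamma$ that $\beta$ is an ordinal and $|y|_\gamma\leq\beta$ for every $y\in S_\gamma$. Set $b=(n)\cat p$. By items (\ref{definabilitycollection}) and (\ref{definabilitywitness}) of Lemma \ref{definability}, the real $b$ halts at every $\gamma\leq\kappa$, hence $b\in D$. Item (\ref{definabilitywitness}) also yields an ordinal $\beta<|b|_\kappa$ such that $|y|_\kappa\leq\beta$ for every $y\in S_\kappa$.
\end{proof}

\begin{corollary}\label{analyticbounded}
For every analytic $S\subseteq D$ there exists $b\in D$ such that $\|y\|<\|b\|$ for every $y\in S$. In particular, $\delta$ is a non-zero limit ordinal.
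\end{corollary}
\begin{proof}
Apply Lemma \ref{boundedness} to the constant family with value $S$. For the second statement, consider the empty set and the singletons.
\end{proof}

\section{Uniform families: the domination lemma}\label{sectiondomination}

The following lemma is the heart of the construction. It shows that an arbitrary growth rate at $\kappa$ can be achieved by a continuous function that preserves halting up to each of the earlier marks.

\begin{lemma}\label{domination}
Let $g:\delta\longrightarrow\delta$ be non-decreasing. Then there exists a continuous $\tau:\omega^\omega\longrightarrow\omega^\omega$ that satisfies the following conditions:
\begin{enumerate}
\item\label{dominationsafe} $\tau[E_\gamma]\subseteq E_\gamma$ for every $\gamma\leq\kappa$,
\item\label{dominationfast} $\|\tau(x)\|>g(\|x\|)$ for every $x\in D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the game in which Player I plays $x$, Player II plays $y$, and Player II wins iff both of the following hold:
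\begin{itemize}
\item[(a)] For every $\gamma\leq\kappa$, if $x\in E_\gamma$ then $y\in E_\gamma$,
\item[(b)] If $x\in D$ then $y\in D$ and $\|y\|>g(\|x\|)$.
\end{itemize}
A winning strategy for Player II is a function $\tau$ as required. So, by $\AD$, it will be enough to rule out a winning strategy $\sigma$ for Player I. Suppose that $\sigma$ is one.

We claim that $\sigma[D_\gamma]\subseteq E_\gamma$ for every $\gamma\leq\kappa$. Pick $y\in D_\gamma$, and set $x=\sigma(y)$. If (b) fails then $x\in D\subseteq E_\gamma$. Otherwise (a) fails, so there exists $\gamma'\leq\kappa$ such that $x\in E_{\gamma'}$ and $y\notin E_{\gamma'}$. Since $y\in D_\gamma$, we must have $\gamma'\geq\gamma$. Hence $x\in E_{\gamma'}\subseteq E_\gamma$, and the claim is proved.

The family $(\sigma[D_\gamma])$ is uniform, because $(D_\gamma)$ is uniform and $\sigma$ is coded by a real. By Lemma \ref{boundedness}, there exists $b\in D$ such that $\|\sigma(y)\|<\|b\|$ for every $y\in D_\kappa=D$. As $\delta$ is a limit ordinal, we can pick $y\in D$ such that $\|y\|>g(\|b\|)$. Set $x=\sigma(y)$. Then (a) holds because $y\in D$, and (b) holds because $g(\|x\|)\leq g(\|b\|)<\|y\|$. So Player II defeats $\sigma$ by playing $y$, which is a contradiction.
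\end{proof}

\section{The Wadge rank: regularity}\label{sectionregularity}

In this section we show that $\delta$ is regular and equal to $\oo(\bD)$. Both facts follow from the next theorem, whose proof iterates the function given by Lemma \ref{domination} along a well-founded relation, at all marks simultaneously.

\begin{theorem}\label{ranktheorem}
Every well-founded relation in $\bD$ has rank less than $\cof(\delta)$.
\end{theorem}
\begin{proof}
Set $\lambda=\cof(\delta)$, and suppose that $R\in\bD$ is a well-founded relation of rank at least $\lambda$. Fix a uniform family $(R_\gamma)$ of relations such that $R_\kappa=R$. Well-foundedness is expressible in second-order arithmetic, so the family remains uniform if each ill-founded $R_\gamma$ is replaced by $\varnothing$. We can therefore assume that every $R_\gamma$ is well-founded. Let $p$ be the real parameter in the definition of this family.

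Fix a strictly increasing sequence $(\nu_\xi:\xi<\lambda)$ that is cofinal in $\delta$. For $\alpha<\delta$, let $g(\alpha)$ be the least term of this sequence that is greater than $\alpha$. Let $\tau=f_t$ be given by applying Lemma \ref{domination} to $g$.

By Lemma \ref{definability}.\ref{definabilitypresent}, there is a $\Sigma_1$ formula $\theta(\gamma,v,\beta)$ which, for $v=\langle m,p,t,z\rangle$ with $m\in\omega$ and $z\in\omega^\omega$, expresses over each $W_\gamma$ that $\beta$ is an ordinal and
$$
\big|f_t\big((m)\cat\langle m,p,t,z'\rangle\big)\big|_\gamma\leq\beta\quad\text{whenever }z'\mathrel{R_\gamma}z.
$$
Let $n$ be such that $\theta=\theta_n$, and define $x_z=(n)\cat\langle n,p,t,z\rangle$ for $z\in\omega^\omega$. For each $z$ and $\gamma$, the set $\{\tau(x_{z'}):z'\mathrel{R_\gamma}z\}$ belongs to $W_\gamma$. So items (\ref{definabilitycollection}) and (\ref{definabilitywitness}) of Lemma \ref{definability} yield the following.
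\begin{itemize}
\item[$\circledast$] If $\tau(x_{z'})$ halts at $\gamma$ whenever $z'\mathrel{R_\gamma}z$, then $x_z$ halts at $\gamma$, and $|x_z|_\gamma>|\tau(x_{z'})|_\gamma$ whenever $z'\mathrel{R_\gamma}z$.
\end{itemize}

\noindent{\bf Claim 1:} $x_z\in E_\gamma$ for every $z\in\omega^\omega$ and $\gamma\leq\kappa$.

We argue by induction on $\gamma$. The inductive hypothesis says that $x_z\in D_\gamma$ for every $z$. Now use a second induction, on $z$ along $R_\gamma$. If $x_{z'}\in E_\gamma$ whenever $z'\mathrel{R_\gamma}z$, then $\tau(x_{z'})\in E_\gamma$ for all such $z'$ by Lemma \ref{domination}.\ref{dominationsafe}. Hence $x_z$ halts at $\gamma$ by $\circledast$. Since $x_z\in D_\gamma$, it follows that $x_z\in E_\gamma$. $\blacksquare$

In particular, each $x_z$ belongs to $D$. By $\circledast$ and Lemma \ref{domination}.\ref{dominationfast},
$$
\|x_z\|>\|\tau(x_{z'})\|>g(\|x_{z'}\|)\quad\text{whenever }z'\mathrel{R}z.
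$$

\noindent{\bf Claim 2:} If $\xi<\lambda$ and $z$ has rank greater than $\xi$ in $R$, then $\|x_z\|>\nu_\xi$.

We argue by induction on $\xi$. Pick $z'\mathrel{R}z$ of rank at least $\xi$. By the inductive hypothesis, $\|x_{z'}\|>\nu_{\xi'}$ for every $\xi'<\xi$. Therefore $\|x_z\|>g(\|x_{z'}\|)\geq\nu_\xi$. $\blacksquare$

Since $\lambda$ is a limit ordinal and $R$ has rank at least $\lambda$, Claim 2 shows that $\{\|x_z\|:z\in\omega^\omega\}$ is cofinal in $\delta$. On the other hand, $\{x_z:z\in\omega^\omega\}$ is an analytic subset of $D$. This contradicts Corollary \ref{analyticbounded}.
\end{proof}

\begin{corollary}\label{regular}
The ordinal $\delta$ is a regular uncountable cardinal, and $\oo(\bD)=\delta$.
\end{corollary}
\begin{proof}
By Proposition \ref{algebra}, the strict part of $\preceq_a$ belongs to $\bD$ for every $a\in D$. So Theorem \ref{ranktheorem} gives $\|a\|<\cof(\delta)$ for every $a\in D$, which means that $\cof(\delta)=\delta$. Since $\bD$ contains a well-order of type $\omega$, the same theorem gives $\delta>\omega$.

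The inequality $\oo(\bD)\leq\delta$ follows from Lemma \ref{wadgerank}.\ref{wadgerankone} and Theorem \ref{ranktheorem}. Given $\xi<\oo(\bD)$, let $r(\xi)$ be the supremum of the ranks of the well-founded relations $R$ such that $\wad(R)\leq\xi$. Then $r(\xi)<\delta$ by Lemma \ref{wadgerank}.\ref{wadgeranktwo} and Theorem \ref{ranktheorem}. The strict parts of the relations $\preceq_a$ show that the range of $r$ is cofinal in $\delta$. Hence $\oo(\bD)\geq\cof(\delta)=\delta$.
\end{proof}

\section{The Wadge rank: the strong partition property}\label{sectionpartition}

The reader who only wants to see that Conjecture \ref{steelconjecture} fails can skip this section. We will code functions $\delta\longrightarrow\delta$ by reals, in such a way that a code has a meaning at every mark. Martin's game will then be played over all marks, in increasing order.

An \emph{index} is a pair $(\gamma,\alpha)$ such that $\gamma\leq\kappa$ is a mark and $\alpha=|x|_\gamma$ for some $x\in E_\gamma$. Indices are well-ordered lexicographically. Those with first coordinate $\kappa$ come last, and we list them in increasing order as $(\kappa,\alpha_\xi)$ for $\xi<\delta$. Thus $|x|_\kappa=\alpha_\xi$ iff $\|x\|=\xi$, for every $x\in D$.

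\begin{definition}
Let $c=\langle e,t\rangle$ be a real, and let $(\gamma,\alpha)$ be an index. Set $P=\{x\in D_\gamma:|x|_\gamma<\alpha\}$ and $Q=\{x\in D_\gamma:|x|_\gamma=\alpha\}$. Define
$$
V_\gamma(c,\alpha)=D_\gamma\cap\big(\mathsf{U}(e,P,Q)\cup f_t[Q]\big)
\quad\text{and}\quad
c_\gamma(\alpha)=\min\{|y|_\gamma:y\in V_\gamma(c,\alpha)\},
$$
where $\min\varnothing=\infty$. We say that $c$ is \emph{good at} $(\gamma,\alpha)$ if $c_\gamma(\alpha)<\infty$. We say that $c$ is \emph{good up to} an index $i$ if it is good at every index $j\leq i$, and \emph{total} if it is good at every index. If $c$ is good at $(\kappa,\alpha_\xi)$, set
$$
F_c(\xi)=\min\{\|y\|:y\in V_\kappa(c,\alpha_\xi)\}.
$$
\end{definition}

By Lemma \ref{definability}.\ref{definabilitypresent}, the function $(c,\alpha)\mapsto V_\gamma(c,\alpha)$ is uniformly $\Sigma_1$. For $\alpha,\beta<\gamma^\ast$, the relations ``$(\gamma,\alpha)$ is an index'', ``$c_\gamma(\alpha)\leq\beta$'' and ``$c_\gamma(\alpha)=\beta$'' are uniformly $\Delta_1$. Furthermore, by Lemma \ref{definability}.\ref{definabilitypast}, the sets
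$$
G_\gamma=\{c\in\omega^\omega:c\text{ is good at every index }(\gamma',\alpha)\text{ such that }\gamma'<\gamma\}
$$
form a uniform family.

In the next lemma, the first component of the code takes care of the values at $\kappa$. The second one ensures goodness everywhere without disturbing those values.

\begin{lemma}\label{codingfunctions}
For every $F:\delta\longrightarrow\delta$ there exists a total $c$ such that $F_c=F$.
\end{lemma}
\begin{proof}
Let $e$ be given by Theorem \ref{uniformcoding}, applied to the map $x\mapsto\|x\|$ and the sets $Z_\xi=\{y\in D:\|y\|=F(\xi)\}$. Set $g(\xi)=\sup\{F(\zeta):\zeta\leq\xi\}$, which is less than $\delta$ by Corollary \ref{regular}. Let $f_t$ be given by applying Lemma \ref{domination} to $g$, and set $c=\langle e,t\rangle$.

Given an index $(\gamma,\alpha)$, pick $x\in E_\gamma$ such that $|x|_\gamma=\alpha$. Then $f_t(x)\in E_\gamma\cap V_\gamma(c,\alpha)$, so $c$ is good at $(\gamma,\alpha)$. Hence $c$ is total. Finally, $V_\kappa(c,\alpha_\xi)$ is the union of a non-empty subset of $Z_\xi$ and a set of reals $y$ such that $\|y\|>g(\xi)\geq F(\xi)$. Therefore $F_c(\xi)=F(\xi)$.
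\end{proof}

\begin{lemma}\label{boundingfunctions}
Let $\sigma:\omega^\omega\longrightarrow\omega^\omega$ be continuous. Assume that, for every index $i$, if $c$ is good up to $i$ then so is $\sigma(c)$. Then there exists $B:\delta\longrightarrow\delta$ such that $F_{\sigma(c)}(\zeta)<B(\eta)$ whenever $\zeta\leq\eta<\delta$, the real $c$ is good up to $(\kappa,\alpha_\zeta)$, and $F_c(\zeta')\leq\eta$ for every $\zeta'\leq\zeta$.
\end{lemma}
\begin{proof}
Fix $\eta<\delta$. It will be enough to show that some ordinal below $\delta$ can serve as $B(\eta)$, as we can then take the least one. Pick $a\in D$ such that $\|a\|=\eta$. For $\gamma\leq\kappa$, let $T_\gamma$ be the set of all pairs $(c,\alpha)$ that satisfy the following conditions:
\begin{itemize}
\item $c\in G_\gamma$,
\item $(\gamma,\alpha)$ is an index and $\alpha\leq|a|_\gamma$,
\item $c_\gamma(\alpha')\leq|a|_\gamma$ for every index $(\gamma,\alpha')$ such that $\alpha'\leq\alpha$.
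\end{itemize}
The family $(T_\gamma)$ is uniform by $\Delta_1$-separation. If $(c,\alpha)\in T_\gamma$ then $c$ is good up to $(\gamma,\alpha)$, hence $\sigma(c)_\gamma(\alpha)<\infty$. So $(c,\alpha)\mapsto\sigma(c)_\gamma(\alpha)$ is a uniformly $\Sigma_1$ function that is defined on all of $T_\gamma$. By $\Sigma_1$-replacement, its restrictions to the sets $T_\gamma$ form a uniform family. It follows that the sets
$$
S_\gamma=\bigcup_{(c,\alpha)\in T_\gamma}\big\{y\in V_\gamma(\sigma(c),\alpha):|y|_\gamma=\sigma(c)_\gamma(\alpha)\big\}
$$
form a uniform family too. Every member of $S_\gamma$ belongs to $D_\gamma$ and halts at $\gamma$, so $S_\gamma\subseteq E_\gamma$. Let $b\in D$ be given by Lemma \ref{boundedness}.

If $\zeta$ and $c$ are as in the statement, then $(c,\alpha_\zeta)\in T_\kappa$. Hence $F_{\sigma(c)}(\zeta)=\|y\|$ for some $y\in S_\kappa$, and therefore $F_{\sigma(c)}(\zeta)<\|b\|$.
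\end{proof}

\begin{theorem}\label{partitiontheorem}
The cardinal $\delta$ has the strong partition property.
\end{theorem}
\begin{proof}
Fix $X\subseteq[\delta]^\delta$. Consider the game in which Player I plays $c$ and Player II plays $d$. If $c$ and $d$ are not both total, let $i$ be the least index at which one of them is not good. In this case, Player I wins iff $c$ is good at $i$. If $c$ and $d$ are both total, define their \emph{outcome} to be the function $\delta\longrightarrow\delta$ given by
$$
\xi\mapsto\sup_{n\in\omega}\max\{F_c(\omega\cdot\xi+n),F_d(\omega\cdot\xi+n)\}.
$$
In this case, Player I wins iff the outcome belongs to $X$.

By $\AD$, one of the players has a winning strategy $\sigma$. If the opponent's real is good up to an index $i$, then so is the response given by $\sigma$, since otherwise the opponent would win under the first rule. This is so whichever player $\sigma$ belongs to. Hence $\sigma$ sends total reals to total reals, and Lemma \ref{boundingfunctions} yields a function $B$ for $\sigma$. Since $\delta$ is regular and uncountable, the set of $\varepsilon<\delta$ such that $B[\varepsilon]\subseteq\varepsilon$ is closed and unbounded in $\delta$. Let $(\varepsilon_\zeta:\zeta<\delta)$ be its increasing enumeration, and set
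$$
H=\{\varepsilon_{\omega\cdot\xi+\omega}:\xi<\delta\}.
$$

We will show that every $h\in[H]^\delta$ is the outcome of a play according to $\sigma$ in which both reals are total. This will give $[H]^\delta\subseteq X$ if $\sigma$ belongs to Player I, and $[H]^\delta\cap X=\varnothing$ if it belongs to Player II.

Write $h(\xi)=\varepsilon_{\omega\cdot k(\xi)+\omega}$, where $k:\delta\longrightarrow\delta$ is strictly increasing. Define
$$
F(\omega\cdot\xi+n)=\varepsilon_{\omega\cdot k(\xi)+n}
$$
for $\xi<\delta$ and $n\in\omega$. Then $F:\delta\longrightarrow\delta$ is strictly increasing, and $\sup_{n\in\omega}F(\omega\cdot\xi+n)=h(\xi)$ for every $\xi$. By Lemma \ref{codingfunctions}, the opponent can play a total real $u$ such that $F_u=F$. Given $\zeta=\omega\cdot\xi+n$, set $\eta=F(\zeta)$. Then $\zeta\leq\eta<h(\xi)$, and $F_u(\zeta')\leq\eta$ for every $\zeta'\leq\zeta$. Since $h(\xi)$ is closed under $B$, we obtain
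$$
F_{\sigma(u)}(\zeta)<B(\eta)<h(\xi).
$$
Therefore the outcome of this play is $h$.
\end{proof}

\section{The failure of closure}\label{sectionclosure}

It remains to examine the classes that lie above $\bD$. Define a relation on $\omega^\omega$ by declaring
$$
x\preceq y\quad\text{iff}\quad y\notin D\ \text{ or }\ (x,y\in D\text{ and }\|x\|\leq\|y\|).
$$
There are reals that halt at no mark, so $\preceq$ is a prewellordering of length $\delta+1$. In particular, ${\preceq}\notin\bD$ by Theorem \ref{ranktheorem}. Also set
$$
C=\omega^\omega\times(\omega^\omega\setminus D),
$$
and observe that $C\in\bD$ by Proposition \ref{algebra}.

\begin{lemma}\label{closurelemma}
Let $\bL$ be a non-selfdual Wadge class such that $\bD\subseteq\bL$. Then there exist $B_0,B_1\in\bL$ such that $B_0\cup C$ is the relation $\preceq$, and $B_1\setminus C$ is its complement.
\end{lemma}
\begin{proof}
Fix a universal set $U$ for $\bL$, whose sections we view as subsets of $\omega^\omega\times\omega^\omega$. Consider the game in which Player I plays $y$ and Player II plays $\langle c,d\rangle$. Player II wins iff either $y\notin D$, or $y\in D$ and there exists $a\in D$ such that $\|y\|\leq\|a\|$, the section $U_c$ is $\preceq_a$, and the section $U_d$ is the complement of $\preceq_a$.

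Suppose that Player I has a winning strategy. Its range is an analytic subset of $D$, so by Corollary \ref{analyticbounded} there exists $a\in D$ such that $\|y\|<\|a\|$ for every $y$ in this range. Both $\preceq_a$ and its complement belong to $\bD\subseteq\bL$. Hence Player II can defeat the strategy by playing a pair $\langle c,d\rangle$ that codes these two sets, which is a contradiction.

Therefore Player II has a winning strategy $y\mapsto\langle c(y),d(y)\rangle$. Define
$$
B_0=\{(x,y):(x,y)\in U_{c(y)}\}\quad\text{and}\quad B_1=\{(x,y):(x,y)\in U_{d(y)}\}.
$$
These are continuous preimages of $U$, so they belong to $\bL$. If $y\in D$ then, for every $x$, we have $x\preceq y$ iff $(x,y)\in B_0$ iff $(x,y)\notin B_1$. If $y\notin D$ then $x\preceq y$ and $(x,y)\in C$ for every $x$. The desired conclusion follows.
\end{proof}

\section{The main result}\label{sectionmain}

We can now put the pieces together. The only part of Theorem \ref{steeltheorem} that enters the proof is the existence of the Steel class and its closure under finite intersections.

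\begin{theorem}\label{main}
Assume $\AD$, and let $A\subseteq\omega^\omega$. Then there exists a projective algebra $\bD$ such that $A\in\bD$ and the following conditions hold:
\begin{enumerate}
\item\label{mainpartition} $\oo(\bD)$ is a regular uncountable cardinal with the strong partition property,
\item\label{mainunion} The Steel class $\bG$ of $\bD$ is not closed under finite unions. In fact, there exist $B\in\bG$ and $C\in\bD$ such that $B\cup C\notin\bG$,
\item\label{mainordinal} $\oo(\bD)$ is not the prewellordering ordinal of any non-selfdual Wadge class that is closed under finite unions and finite intersections.
\end{enumerate}
\end{theorem}
\begin{proof}
Pick a reflecting mark $\kappa$ by Proposition \ref{reflectingexists}, and let $\bD$ and $\delta$ be as in Section \ref{sectionuniformbasic}. By Proposition \ref{algebra}, $\bD$ is a projective algebra that contains $A$. Corollary \ref{regular} and Theorem \ref{partitiontheorem} show that $\oo(\bD)=\delta$ and that condition (\ref{mainpartition}) holds.

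To prove (\ref{mainunion}), apply Lemma \ref{closurelemma} with $\bL=\bG$. Since $\bG$ is closed under finite intersections and contains the complement of $C$, we have $B_1\setminus C\in\bG$. This means that ${\preceq}\in\bGc$. As ${\preceq}\notin\bD=\bG\cap\bGc$, we conclude that $B_0\cup C={\preceq}\notin\bG$.

To prove (\ref{mainordinal}), let $\bL$ be a non-selfdual Wadge class that is closed under finite unions and intersections. If $\bL\subseteq\bD$, then its prewellordering ordinal is less than $\delta$ by Lemma \ref{wadgerank}.\ref{wadgeranktwo} and Theorem \ref{ranktheorem}. Otherwise $\bD\subseteq\bL$, and Lemma \ref{closurelemma} shows that ${\preceq}\in\bL\cap\bLc$. In this case, the prewellordering ordinal of $\bL$ is at least $\delta+1$.
\end{proof}

\begin{corollary}
Conjecture \ref{steelconjecture} is false. The ordinals $\oo(\bD)$ of the algebras that satisfy conditions (\ref{mainpartition})--(\ref{mainordinal}) of Theorem \ref{main} are cofinal in $\Theta$.
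\end{corollary}
\begin{proof}
Given $\lambda<\Theta$, carry out the construction with a prewellordering $A$ of length $\lambda$. Then $\lambda<\oo(\bD)$ by Theorem \ref{ranktheorem} and Corollary \ref{regular}. Furthermore, $\oo(\bD)<\Theta$ because $\oo(\bD)=\delta$ is the length of a norm on $D$.
\end{proof}

We end by observing that the last part of Theorem \ref{steeltheorem} is sharp. Assume $V=L(\omega^\omega)$, let $A=\varnothing$, and let $\kappa=\bdelta^2_1$. We use the following standard facts (see \cite[Section 2.4]{koellnerwoodin} and \cite{martinsteel}). The ordinal $\kappa$ is a limit of admissible ordinals, and every true $\Sigma_1$ statement with real parameters holds in $L_\kappa$. The sets of reals that are $\Sigma_1$-definable over $L_\kappa$ from real parameters are the $\bS^2_1$ sets, and these are $\kappa$-Suslin. Finally, a prewellordering of length $\kappa$ is definable over $L_\kappa$.

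The statement that $x$ fails to halt at some mark is $\Sigma_1$ in $x$. It follows that $\kappa$ is reflecting and that $C\in\bS^2_1$. Moreover, $\bD$ contains a prewellordering of length $\kappa$, so $\delta>\kappa$. Hence the resulting Steel class is closed under unions with $\bP^2_1$ sets by Theorem \ref{steeltheorem}, while it is not closed under unions with $\bS^2_1$ sets.

\section*{List of symbols and terminology}

Each item is listed under the section that introduces it.

\begin{itemize}
\item[Section \ref{sectionintroduction}:] Wadge class, dual class $\bGc$, selfdual, projective algebra, $\oo(\bD)$, Steel class.
\item[Section \ref{sectionpreliminaries}:] coded function $f_t$, rank of a relation, Wadge rank $\wad(B)$, universal set, prewellordering ordinal, $\Theta$, $[H]^\delta$, strong partition property, $\mathsf{U}(e,P,Q)$.
\item[Section \ref{sectionadmissible}:] level $L_\alpha$, admissible, mark, $\gamma^\ast$, $W_\gamma$, uniformly $\Sigma_1$, halting, $|x|_\gamma$, $D_\gamma$, $E_\gamma$, reflecting mark.
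\item[Section \ref{sectionuniformbasic}:] $\kappa$, $D$, $\delta$, $\|x\|$, uniform family, the algebra $\bD$, $\preceq_a$.
\item[Section \ref{sectionpartition}:] index, $\alpha_\xi$, $V_\gamma(c,\alpha)$, $c_\gamma(\alpha)$, good, total, $F_c$, $G_\gamma$.
\item[Section \ref{sectionclosure}:] $\preceq$, $C$.
\end{itemize}

\end{document}
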